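# The low Mach number limit of confined non-isentropic flows with ill-prepared data, for almost every entropy

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the low Mach number limit with ill-prepared data and entropy variations of order one, in dimension at least two, when sound cannot escape. We treat the Euler equations on the torus and in bounded domains, and ideal magnetohydrodynamics on the torus. For every initial incompressible velocity, every rapidly decaying acoustic spectrum of arbitrary size, and almost every initial entropy, the solutions converge on a time interval independent of the Mach number. The limit is the averaged system predicted by Métivier and Schochet. When sound is present, it is almost surely not a solution of the incompressible equations. For an explicit exceptional datum there is a continuum of different limits.

## 1. Introduction

### 1.1 The problem

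Let $\Omega$ be the torus $\mathbb T^d$, $d\ge2$, or a smooth bounded connected domain in $\mathbb R^d$, $d=2,3$, with outer normal $\nu$. Consider an ideal gas with density $\varrho$, entropy $S$ and pressure $(\varrho\theta)^\gamma/\gamma$, where $\theta=e^{S/\gamma}$ and $\gamma>1$. At Mach number $\varepsilon$, write $\varrho\theta=1+\varepsilon p$. The equations are

$$
\begin{aligned}
&\partial_tp+\operatorname{div}(pv)+\varepsilon^{-1}\operatorname{div}v=0,\qquad \partial_t\theta+v\cdot\nabla\theta=0,\\
&\theta^{-1}(\partial_tv+v\cdot\nabla v)+\varepsilon^{-1}(1+\varepsilon p)^{\gamma-2}\nabla p=(1+\varepsilon p)^{-1}\big(B\cdot\nabla B-\tfrac12\nabla|B|^2\big),\\
&\partial_tB+v\cdot\nabla B-B\cdot\nabla v+B\operatorname{div}v=0,\qquad \operatorname{div}B=0 .
\end{aligned}\tag{1}
$$

For $B=0$ these are the non-isentropic Euler equations. If $\Omega$ has a boundary, we take $B=0$ and impose $v\cdot\nu=0$. We choose the reference pressure so that the conserved quantity $\int p$ vanishes. Throughout, $s>d/2+5$ is an integer and $\|\cdot\|_\sigma$ is the $H^\sigma$ norm.

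Uniform bounds are known:

**(U)** If the data are bounded in $H^s$, with $\theta$ bounded below, then for small $\varepsilon$ the solutions exist and are bounded in $H^s$ on an interval depending only on those bounds. If there is a boundary, the data must satisfy the compatibility conditions up to order $s-1$.

This is due to Métivier and Schochet [13] on the torus and to Alazard [1] in bounded domains. For $B\ne0$, with $d=2,3$ and $s$ even, it is due to Jiang, Ju and Li [12, Theorem 1.1 and Remarks 1.1–1.2 of the arXiv version].

For (1) and its viscous versions, the limit has been identified in the following situations.

* **Sound is absent**, that is, the data are well prepared: see Schochet [16] and, recently, Gu, Jiang, Ju and Ou [11].
* **Sound escapes to infinity:** see [13, 1, 2, 12, 19].
* **The entropy is asymptotically constant**, so that the acoustic operator has constant coefficients: see [17, 18, 8]. The theorem of Ou and Yang [15] on non-resistive magnetohydrodynamics in bounded domains, which motivated this work, is of this kind.
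* **The dimension is one:** see Métivier and Schochet [14].

In the remaining case, sound is trapped and its frequencies depend on the unknown entropy. They can cross or resonate as the fluid moves. The expected limit was derived formally by Bresch, Desjardins, Grenier and Lin [6] and by Métivier and Schochet [14], who proved a generic averaging theorem for certain finite-dimensional truncations. Bresch, Desjardins and Grenier [5] obtained measure estimates related to eigenvalue crossings. The recent paper [10] discusses the limit under the assumption that the limiting spectrum is simple and non-resonant.

Convergence in bounded domains and on multidimensional tori is stated as an open problem in [12]. To my knowledge, no convergence theorem without assumptions on the unknown limit was available.

### 1.2 Results

Let $L_\theta=-\operatorname{div}(\theta\nabla\,\cdot)$, with Neumann conditions if there is a boundary. Denote its eigenvalues by $0=\lambda_0<\lambda_1\le\lambda_2\le\cdots$ and real orthonormal eigenfunctions by $\phi_j$. Put $\omega_j=\sqrt{\lambda_j}$. Decompose

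$$v=u+\theta\nabla\psi,\qquad L_\theta\psi=-\operatorname{div}v,\qquad \textstyle\int\psi=0 .$$

Then $u$ is divergence free and tangent to the boundary. The *slow variables* are $Y=(u,B,\theta)$ and the *sound field* is $W=(p,\psi)$. For $j\ge1$ put

$$p_j=\textstyle\int p\phi_j,\qquad \psi_j=\int\psi\phi_j,\qquad z_j=p_j+i\omega_j\psi_j .$$

The *action* of mode $j$ is $|z_j|^2/(2\omega_j)$. The averaged system with constant actions $I_j$ is

$$
\begin{aligned}
&\theta^{-1}(\partial_tu+u\cdot\nabla u)+\nabla\Pi=B\cdot\nabla B+m\nabla\theta,\qquad \operatorname{div}u=\operatorname{div}B=0,\\
&\partial_tB+u\cdot\nabla B=B\cdot\nabla u,\qquad \partial_t\theta+u\cdot\nabla\theta=0,\qquad u\cdot\nu|_{\partial\Omega}=0,
\end{aligned}\tag{2}
$$

$$m=\sum_{j\ge1}\frac{I_j}{2\omega_j(\theta)}\,|\nabla\phi_j(\theta)|^2 .\tag{3}$$

**The data.** Fix divergence-free tangent fields $u_0,B_0\in H^s$, a function $S_*\in H^s$, and actions satisfying

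$$0\le I_j\le Ce^{-j^\alpha}\quad\text{for some }\alpha>1/d\text{ and }C<\infty .\tag{4}$$

No smallness is assumed. Condition (4) allows any finite number of modes. It also allows any sound field smoothed by $e^{-\tau L_\theta}$, however small $\tau>0$ is.

Let $e_k$ be the real trigonometric monomials, ordered by frequency, of $\mathbb T^d$ or of a torus containing $\overline\Omega$. Choose weights $\sigma_k\ge ck^{-C}$ with $\sum\sigma_k\|e_k\|_s<\infty$; this sum may be arbitrarily small. Let $\xi_k$ be independent and uniform on $[-1,1]$, and set

$$\theta_0=\exp\Big(S_*+\sum_k\sigma_k\xi_ke_k\Big),\qquad Y_0=(u_0,B_0,\theta_0).$$

An *admissible family on $[0,T]$* is a family of solutions of (1), with $\varepsilon\to0$, that is bounded in $L^\infty(0,T;H^s)$ and whose initial data converge in $L^2$ to a datum with slow variables $Y_0$ and actions $I_j$. The phases of the $z_j$ are arbitrary, and no rate of convergence is required. Such families exist by (U); compatible data are constructed in §6.

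**Theorem 1.**

**(a)** *Almost surely there is $T>0$ such that (2)–(3) has a unique solution $Y\in L^\infty(0,T;H^s)$ with datum $Y_0$, and the spectrum of $L_{\theta(t)}$ is simple for every $t\in[0,T]$. Every admissible family on $[0,T']$, $T'\le T$, satisfies*

$$Y^\varepsilon\to Y\ \text{ in }C([0,T'];H^{s-1}),\qquad (p^\varepsilon,v^\varepsilon)\rightharpoonup(0,u)\ \text{ weakly-* in }L^\infty(0,T';H^s).$$

*For each $j$, the action of mode $j$ converges to $I_j$ uniformly in time.*

**(b)** *If some $I_j\neq0$, then almost surely $m\nabla\theta$ is not a gradient at $t=0$. Hence the limit does not solve the inhomogeneous incompressible Euler or MHD equations.*

**(c)** *There is a deterministic $T_0>0$, independent of the actions, such that for the actions $\mu I_j$ the probability that (a) holds with $T=T_0$ tends to $1$ as $\mu\to0$.*

Some data must be excluded.

**Theorem 2.** *In the unit disc, with $B=0$, there is a smooth datum with one excited mode whose admissible families have a continuum of distinct limits $Y$.*

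Theorem 1 has two restrictions that I do not remove. The sound field must satisfy (4), which is stronger than Sobolev regularity. Also, $T$ depends on the datum, and I do not show that it always reaches the time given by (U).

### 1.3 Method

We first cut off the small divisors in (3), as in KAM theory, and obtain a smooth flow (§2). The main step is a quantitative form of the von Neumann–Wigner non-crossing rule, together with a non-resonance estimate, valid for all modes and all times along this flow (§3). First variations of eigenvalues can degenerate, so we use second variations in rapidly oscillating directions.

We then prove a weak–strong uniqueness theorem: a solution of (2)–(3) with these spectral properties is the only possible limit of (1) (§4). The use of weak limits to obtain adiabatic invariants is in the spirit of Bornemann [4].

## 2. A regularized averaged system

A *bounded set* of functions $\theta$ always has a positive lower bound. Let $s-4\le\sigma\le s$. On bounded sets of $H^\sigma$, the min-max principle and elliptic regularity give, for $j\ge1$,

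$$cj^{2/d}\le\lambda_j\le Cj^{2/d},\qquad|\lambda_j(\theta)-\lambda_j(\theta')|\le C\lambda_j\|\theta-\theta'\|_{L^\infty},\qquad\|\phi_j\|_{\sigma+1}\le Cj^C.\tag{5}$$

We use the following form of analytic perturbation theory.

**(P)** Suppose a group of eigenvalues with indices at most $J$ lies at distance at least $g\in(0,1]$ from the others. Its spectral projection and reduced resolvent extend holomorphically to a complex ball of radius $(2J/g)^{-C}$ about $\theta$, with bound $(2J/g)^C$. This holds for a ball in $C^0$ and operators $(H^1)'\to H^1$. It also holds for a ball in $H^\sigma$ and operators $H^{\sigma-1}\to H^{\sigma+1}$.

Indeed, the resolvent has these bounds on a contour separating the group, by elliptic regularity and interpolation. Since $L_\theta$ is linear in $\theta$, a Neumann series gives (P). Cauchy's estimates then bound each derivative by a power of $2J/g$.

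Write

$$g_j=\min(1,\lambda_j-\lambda_{j-1},\lambda_{j+1}-\lambda_j),\qquad R_{jkl}=\omega_j+\omega_k-\omega_l,\qquad b_{jk}(h)=\int h\nabla\phi_j\cdot\nabla\phi_k .$$

Fix $\beta\in(1/d,\alpha)$. A path $\theta(t)$ is *Diophantine* if, for some $c>0$ and all $t$,

$$g_j\ge ce^{-j^\beta}\quad(j\ge1),\qquad |R_{jkl}|+|\dot R_{jkl}|\ge ce^{-l^\beta}\quad(1\le j,k<l).\tag{6}$$

Let $\chi$ be a smooth cutoff equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty]$. For $\kappa\in(0,1]$ define

$$Q_j^\kappa=\kappa^{2d}e^{-4dj^\beta}\sum_{i\ne j}(\lambda_i-\lambda_j)^{-2d},\qquad m^\kappa(\theta)=\sum_j\chi(Q_j^\kappa)\frac{I_j}{2\omega_j}|\nabla\phi_j|^2 .$$

The sum in $Q_j^\kappa$ is at most $Cjg_j^{-2d}$. Consequently:

$$\text{if } g_j\ge ce^{-j^\beta},\text{ then }Q_j^\kappa<1\text{ whenever }j\ge j(c)\text{ or }\kappa\le\kappa(c).\tag{7}$$

Call a map *regular* if it is smooth and each derivative is bounded on bounded sets. Then $m^\kappa:H^\sigma\to H^\sigma$ is regular. To see this, note that $g_j\ge\frac12\kappa e^{-2j^\beta}$ on the support of the $j$-th term. The sum in $Q_j^\kappa$ is the trace of the $2d$-th power of the reduced resolvent, and the embedding $H^1\subset L^2$ is in the Schatten class of order $2d$. By (P), any fixed derivative of the $j$-th term is therefore $O(I_je^{Cj^\beta})$. This is summable by (4).

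**Lemma 3.** *There is $T_\kappa>0$ such that, for every $\xi$, system (2) with $m=m^\kappa(\theta)$ has a solution $Y^\kappa$ on $[0,T_\kappa]$ with datum $Y_0$, bounded in $H^s$ uniformly in $\xi$. Its last component $\Theta(t,\xi)$ has the following properties.*

1. *The first two time derivatives of $\Theta$ are bounded in $C^0$. As a $C^0$-valued function of any finite set of the $\xi_k$, it is $C^3$, with uniform bounds when increments are measured in $\ell^\infty$.*
2. *For every $(t,\xi)$, $h\in H^s$ and $K\ge2$, there is a vector $y\in\mathbb R^K$ with*
$$|y|\le K^C\|h\|_s,\qquad\|D_\xi\Theta(t,\xi)y-h\|_{L^\infty}\le CK^{-1/d}\|h\|_s.\tag{8}$$

*Moreover, suppose two solutions of (2) have the same datum and are bounded in $H^s$ on some interval, one with $m=m^\kappa(\theta)$ and the other with $m=m^\kappa(\theta)+m'$. Then they differ in $H^{s-1}$ by at most $C\|m'\|_{L^\infty H^{s-1}}$.*

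*Proof.* Let $\mathcal P$ be the Leray projection. Since $\operatorname{curl}(f\nabla g)=\nabla f\wedge\nabla g$, the div–curl estimate gives

$$\|\mathcal P(f\nabla g)\|_\sigma\le C\|f\|_\sigma\|g\|_\sigma .$$

Thus the force $\mathsf f=\mathcal P(m\nabla\theta)$ loses no derivative. The momentum equation reads $u_t+u\cdot\nabla u-\theta B\cdot\nabla B=\theta(\mathsf f-\nabla\pi)$, where

$$\operatorname{div}(\theta\nabla\pi)=\operatorname{div}(\theta\mathsf f)+\partial_i(\theta B_k)\partial_kB_i-\partial_iu_k\partial_ku_i,\qquad\theta\partial_\nu\pi=u\cdot(u\cdot\nabla\nu).$$

The system therefore has the form $Y_t+A(Y)\cdot\nabla Y=\mathcal N(Y)$, with $\mathcal N$ regular on $H^\sigma$. The left side is symmetrized by $\operatorname{diag}(\theta^{-1},1,1)$ and produces no boundary terms.

The usual $H^\sigma$ energy estimates follow. They give local existence as for the inhomogeneous Euler equations [3]: treat $\mathsf f$ as a given force and iterate, with bounds in $H^s$ and contraction in $H^{s-1}$. They also give the final assertion.

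A finite difference of order $i\le4$ of solutions with respect to the data solves a linear system with the same principal part. Its source contains one space derivative of differences of lower order. By induction, it is bounded in $H^{s-i}$ by a constant times the product of the $H^s$ norms of the increments. This gives the regularity in $\xi$. The time derivatives are bounded by the equations.

Let $Z$ solve the linearized system with datum $(0,0,h_0)$, and put $\mathcal J_th_0=Z_\theta(t)$. We have $\|Z(t)\|_\sigma\le C\|h_0\|_\sigma$ for $\sigma=s-2,s-1$, and

$$(\partial_t+u\cdot\nabla)Z_\theta=-Z_u\cdot\nabla\theta .$$

So $\mathcal J_t$ differs by $O(t)$, as an operator on $H^{s-1}$, from transport by $u$. It is uniformly invertible if $T_\kappa$ is small.

Approximate $\theta_0^{-1}\mathcal J_t^{-1}h$ in $H^{s-2}$ by the first $K$ terms $\sum y_k\sigma_ke_k$ of its Fourier series, after a Sobolev extension if necessary. The error is $O(K^{-1/d}\|h\|_s)$. The lower bound on $\sigma_k$ gives (8). ∎

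## 3. Crossings and resonances are improbable

In this section $\Theta$ is as in Lemma 3. Constants depend only on $\Omega$, $s$ and the bounds stated there. For $J\ge2$ put

$$\Lambda_J=\exp(J^{1/d}\log J).$$

The letter $\Lambda$ denotes a number at least $\Lambda_J$. Multiplicative constants are absorbed into powers of $J$ or $\Lambda$.

**Proposition 4.** *For $0<\delta<1$, outside an event of probability at most $\Lambda_J^C\delta^c$, we have for all $t\in[0,T_\kappa]$*

$$g_j\ge\delta\quad(j\le J),\qquad|R_{jkl}|+|\dot R_{jkl}|\ge\delta\quad(j,k<l\le J).$$

*In particular, $\Theta(\cdot,\xi)$ is almost surely Diophantine.*

The last assertion follows from the Borel–Cantelli lemma with $\delta=e^{-J^\beta}$, because $\beta>1/d$.

Let $\mathcal A_n(\delta)$ be the event that $\lambda_{j+n-1}-\lambda_j\le\delta$ for some $t$ and some $1\le j\le J$.

### 3.1 Large clusters

**Lemma 5.** $\mathbf P(\mathcal A_{2d+1}(\delta))\le J^C\delta$.

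*Proof.* Fix $t$ and $E\le CJ$. We show that $[E-\delta,E+\delta]$ contains at least $2d+1$ positive eigenvalues with probability at most $J^C\delta^3$. By (5), grids of mesh $\delta J^{-C}$ in $t$ and $E$ then prove the lemma.

We use Alexandrov's bound for the Hessian determinant of a convex function. Choose a smooth convex $\Gamma$ that vanishes on $[E+2\delta,\infty)$, with $|\Gamma'|\le4$ and $\Gamma''=1/\delta$ on $[E-\delta,E+\delta]$. The function $\mathcal F(\theta)=\operatorname{tr}\Gamma(L_\theta)$ is smooth, since locally it involves only a finite-dimensional spectral subspace. The standard perturbation formulas are

$$D\mathcal F(h)=\sum_i\Gamma'(\lambda_i)b_{ii}(h),\qquad D^2\mathcal F(h,h)=\sum_{i,k}\frac{\Gamma'(\lambda_i)-\Gamma'(\lambda_k)}{\lambda_i-\lambda_k}\,b_{ik}(h)^2,$$

with $\Gamma''$ in place of the quotient at equal eigenvalues. Hence $|D\mathcal F(h)|\le J^C\|h\|_{L^\infty}$ and $D^2\mathcal F\ge0$. If $V$ is the span of the eigenfunctions with positive eigenvalues in the interval, then

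$$D^2\mathcal F(h,h)\ge\delta^{-1}\Big(\int h|\nabla f|^2\Big)^2\quad\text{for every unit }f\in V.\tag{9}$$

Suppose $\dim V\ge2d+1$. Successively choose unit vectors $f_1,f_2,f_3\in V$ and points $x_i$ maximizing $|\nabla f_i|$, such that $\nabla f_i(x_k)=0$ for $k<i$. This imposes at most $2d$ linear conditions on each $f_i$. The matrix $(|\nabla f_i(x_k)|^2)$ is triangular. Its diagonal entries are at least $c$, and all its entries are at most $J^C$.

Approximate the point masses at the $x_k$ by bumps of width $J^{-C}$, and apply (8) with $K=J^C$. For the linear forms

$$\ell_i(y)=\int|\nabla f_i|^2D_\xi\Theta\,y$$

we obtain vectors $y_1,y_2,y_3\in\mathbb R^K$ with $|y_k|\le J^C$ and $|\det(\ell_i(y_k))|\ge c$. By multilinearity, the restriction of $(\ell_1,\ell_2,\ell_3)$ to some three coordinates has determinant at least $J^{-C}$ in absolute value.

Fix such a triple of coordinates, call them $\xi'$, and freeze the others. The function $\mathcal G=\mathcal F\circ\Theta+J^C|\xi'|^2$ is strictly convex on $[-1,1]^3$. Its gradient is injective and bounded by a power of $J$, so

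$$\int\det D^2\mathcal G\,d\xi'\le J^C .$$

On the part of the event associated with this triple, (9) gives $\det D^2\mathcal G\ge J^{-C}\delta^{-3}$. Sum over the at most $K^3$ triples. ∎

### 3.2 Second variations

Fix $\theta$ in the range of $\Theta$. Let $\mathcal I$ be a set of at most $2d$ consecutive positive indices, none exceeding $J+2d$, whose eigenvalues lie at distance at least $\Lambda^{-C}$ from all others.

For $\|h\|_{L^\infty}\le\Lambda^{-C}$ and $i\in\mathcal I$, let $\Phi_i(h)$ be the element of the corresponding spectral subspace of $L_{\theta+h}$ whose projection on $\operatorname{span}\{\phi_k:k\in\mathcal I\}$ is $\phi_i$. This basis is close to orthonormal. In it, $L_{\theta+h}$ has the matrix

$$M_{ik}(h)=\lambda_i\delta_{ik}+\int h\nabla\Phi_i(h)\cdot\nabla\phi_k .$$

To first order $\Phi_i=\phi_i-X_i(h)$, where

$$X_i(h)=\sum_{l\notin\mathcal I}\frac{b_{il}(h)}{\lambda_l-\lambda_i}\,\phi_l .$$

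Therefore, at $h=0$,

$$DM_{ik}(h)=b_{ik}(h),\qquad D^2M_{ik}(h,h)=-2\int h\nabla X_i(h)\cdot\nabla\phi_k.\tag{10}$$

The next computation is the laminate corrector of homogenization theory. Let $\zeta$ be a unit vector, and let $\varphi$ be a standard bump on a ball in $\Omega$ of radius at least $\Lambda^{-C}$. For a fixed integer $r$ and $|c|=1$, put

$$h(x)=\varphi(x)\,w'(\zeta\cdot x/\eta),\qquad w(y)=\sum_{n=1}^rc_n\sin ny .\tag{11}$$

**Lemma 6.** *For this $h$ and $i,k\in\mathcal I$, we have $b_{ik}(h)=O(\Lambda^C\eta)$ and*

$$\nabla X_i(h)=\theta^{-1}h\,(\partial_\zeta\phi_i)\,\zeta+O_{L^2}(\Lambda^C\eta).$$

*Proof.* The first claim follows by integration by parts. For the second, set $\tilde X=\eta\theta^{-1}\varphi\,(\partial_\zeta\phi_i)\,w(\zeta\cdot x/\eta)$. Then $\tilde X=O(\Lambda^C\eta)$ and

$$\theta\nabla\tilde X-h\nabla\phi_i=-w'V+O(\Lambda^C\eta),\qquad V=\varphi(\nabla\phi_i-\zeta\,\partial_\zeta\phi_i).$$

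Since $V\perp\zeta$, for every $f\in H^1$ we have

$$-\int w'V\cdot\nabla f=\int w'f\operatorname{div}V=-\eta\int w\,\partial_\zeta(f\operatorname{div}V)=O(\Lambda^C\eta)\|f\|_1 .$$

So $(L_\theta-\lambda_i)\tilde X=-\operatorname{div}(h\nabla\phi_i)+O(\Lambda^C\eta)$ in $(H^1)'$. Applying the reduced resolvent gives $X_i=\tilde X+O_{H^1}(\Lambda^C\eta)$. ∎

Call a real function $f$ *nondegenerate at $\theta$* if it has the following two properties.

* **(N1)** On the $C^0$ ball of radius $\Lambda^{-C}$ about $\theta$, its derivatives of orders one to three are bounded by $\Lambda^C$. Moreover $Df(\theta)h=\int Gh$ with $\|G\|_s\le\Lambda^C$.
* **(N2)** For each $r$ there are $h_1,\dots,h_r$ with $\|h_n\|_s\le\Lambda^{C(r)}$ such that $|D^2f(\theta)(h,h)|\ge|c|^2$ for all $h=\sum c_nh_n$.

All the functions below satisfy (N1), by (P), (5) and (10). To prove (N2), it suffices to show that on the functions (11)

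$$D^2f(h,h)=-\int\theta^{-1}\mathsf T(\zeta,\zeta)h^2+O(\Lambda^C\eta),\qquad\|\mathsf T\|_{C^1}\le\Lambda^C,\quad\|\mathsf T\|_{C^0}\ge\Lambda^{-C},\tag{12}$$

for some symmetric tensor field $\mathsf T$. Indeed, choose $\zeta$ and a ball of radius $\Lambda^{-C}$ on which $|\mathsf T(\zeta,\zeta)|\ge\Lambda^{-C}$. Then take $\eta$ to be a large negative power of $\Lambda$, and rescale the $r$ functions in (11).

**Lemma 7 (crossings).** *Suppose $i,k\in\mathcal I$ are distinct and $|\lambda_i-\lambda_k|\le\Lambda^{-C}$, with $C$ large. Put $F=(M_{ii}-M_{kk},\,M_{ik}+M_{ki})$. Then $a\cdot F$ is nondegenerate at $\theta$ for every unit $a\in\mathbb R^2$.*

*Proof.* By (10) and Lemma 6, the expansion in (12) holds with

$$\mathsf T(\zeta,\zeta)=2a_1\big((\partial_\zeta\phi_i)^2-(\partial_\zeta\phi_k)^2\big)+4a_2\,\partial_\zeta\phi_i\,\partial_\zeta\phi_k=4\,\partial_\zeta f_1\,\partial_\zeta f_2,$$

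where $f_1,f_2$ is a suitable orthonormal basis of $\operatorname{span}(\phi_i,\phi_k)$. There is a ball $D\subset\Omega$ of radius $J^{-C}$ on which $|\nabla f_1|\ge c$. It remains to show that $\sup_D|\nabla f_2|\ge\Lambda^{-C}$.

We use the following standard consequence of the three-ball and doubling inequalities [9]; compare [7]. Let $U$ solve a uniformly elliptic equation $\operatorname{div}(A\nabla U)=0$, with $A$ symmetric and Lipschitz, in a connected open set $\mathcal O$. Let $\mathcal K\subset\mathcal O$ be compact. If $\sup_{\mathcal O}|U|\le e^n\sup_{\mathcal K}|U|$ with $n\ge1$, then

$$\sup_{|x'-x|<\rho}|U(x')|\ge\rho^{Cn}\sup_{\mathcal K}|U|\qquad(x\in\mathcal K,\ \rho\le\rho_0).$$

Here $C$ and $\rho_0$ depend only on the sets and on the ellipticity and Lipschitz constants.

Write $f_2=c_i\phi_i+c_k\phi_k$, and take

$$U(x,y)=c_i\phi_i(x)e^{\omega_iy}+c_k\phi_k(x)e^{\omega_ky},\qquad \mathcal K=\overline\Omega\times[-1,1].$$

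This function solves $\operatorname{div}_x(\theta\nabla_xU)+U_{yy}=0$. If there is a boundary, reflect evenly in normal coordinates; the coefficients remain Lipschitz. By (5), we may take $n=CJ^{1/d}$.

For $|y|\le J^{-1}$ we have $U=e^{\omega_iy}f_2+O(J^C|\lambda_i-\lambda_k|)$. It follows that $\sup_D|f_2|\ge\Lambda_J^{-C}$. On the other hand, testing $(L_\theta-\lambda_i)f_2=O_{L^2}(|\lambda_i-\lambda_k|)$ against a bump in $D$ bounds a weighted mean of $f_2$ on $D$, and so

$$\sup_D|f_2|\le J^C\big(\sup_D|\nabla f_2|+|\lambda_i-\lambda_k|\big).$$

The claim follows. ∎

**Lemma 8 (resonances).** *Suppose $j,k<l\le J$, that $g_j,g_k,g_l\ge\Lambda^{-C}$, and that $|R_{jkl}|\le J^{-C}$ with $C$ large. Then $R=R_{jkl}$ is nondegenerate at $\theta$.*

*Proof.* Let $\sum^\pm$ denote the sum over $i=j,k,l$ with signs $+,+,-$. By (10) and Lemma 6, the expansion in (12) holds with

$$\mathsf T=\sum\nolimits^\pm\omega_i^{-1}\nabla\phi_i\otimes\nabla\phi_i .$$

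Put $U=\sum^\pm\omega_i\phi_i^2$ and $V=\sum^\pm\omega_i^{-1}\phi_i^2$. The eigenvalue equations give

$$\nabla U=\theta\nabla\operatorname{tr}\mathsf T-2\operatorname{div}(\theta\mathsf T),\qquad\int U=R,\qquad L_\theta V=2U-2\theta\operatorname{tr}\mathsf T,$$

and $V$ satisfies the Neumann condition. Hence $\|U\|_{L^\infty}$ and the oscillation of $V$ are both at most $C(\|\mathsf T\|_{C^1}+|R|)$.

At a zero of $\phi_l$ we have $0\le V\le U/\lambda_1$. So the same bound holds for $\|V\|_{L^\infty}$. But

$$\int V=\omega_j^{-1}+\omega_k^{-1}-\omega_l^{-1}\ge\omega_l^{-1}.$$

Thus $\|\mathsf T\|_{C^1}\ge c/\omega_l$. Interpolating with $\|\mathsf T\|_{C^2}\le J^C$ gives $\|\mathsf T\|_{C^0}\ge J^{-C}$. ∎

### 3.3 From nondegeneracy to probability

**Lemma 9.** *Fix $t$, $q\in\{1,2\}$ and an event $\mathcal E$. Suppose that for each $\xi_*\in\mathcal E$ there is an $\mathbb R^q$-valued function $F$ near $\theta_*=\Theta(t,\xi_*)$ such that:*

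* *$a\cdot F$ is nondegenerate at $\theta_*$ for every unit $a$, with uniform constants;*
* *$|F(\Theta(t,\xi))|\le\delta$ whenever $\xi\in\mathcal E$ and $\Theta(t,\xi)$ lies in the ball of (N1).*

*Then $\mathbf P(\mathcal E)\le\Lambda^C\delta^{q-1/4}$.*

*Proof.* Write $s_r$ for the $r$-th largest singular value.

*Step 1: an elementary estimate.* Let $A\ge2$. Let $f$ be a map with at most $A$ components, on a cube of dimension at most $A$ and side in $[1/A,2]$. Suppose its first and second partial derivatives are bounded by $A$. Then

$$\{|f|\le\delta,\ s_r(Df)\ge1/A\}\ \text{ has relative measure at most }A^{C_r}\delta^r,\tag{13}$$

where $C_r$ depends only on $r$.

Indeed, at each point of this set some $r\times r$ submatrix of $Df$ has an inverse bounded by a power of $A$, by the Cauchy–Binet formula. Subdivide into cubes whose side is a large negative power of $A$. On each subcube meeting the set, the corresponding $r$ components are bi-Lipschitz in the corresponding $r$ variables, with constant a power of $A$. Fubini's theorem gives (13).

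Fix an integer $r\ge8C_q+1$.

*Step 2: transfer to $\xi$.* Regard $\tilde F=F\circ\Theta$ as a function of the first $K$ coordinates, where $K$ is a sufficiently large power of $\Lambda$. We claim that at $\xi_*$, for each unit $a$,

$$|\nabla(a\cdot\tilde F)|\ge\Lambda^{-C}\quad\text{or}\quad s_r\big(D^2(a\cdot\tilde F)\big)\ge\Lambda^{-C}.\tag{14}$$

Apply (8) to the functions in (N2). We obtain vectors $y_n$ with $|y_n|\le\Lambda^C$ such that, for $y=\sum c_ny_n$,

$$|D^2(a\cdot\tilde F)(y,y)|\ge\big(\tfrac12-\Lambda^C\|G\|_{L^1}\big)|c|^2 .$$

Here $G$ is the function in (N1), and the last term accounts for $D_\xi^2\Theta$. If that term is at most $1/4$, the second alternative holds. Otherwise $\|G\|_{L^2}\ge\Lambda^{-C}$, and (8) with $h=G$ and a larger $K$ gives the first alternative.

*Step 3: counting.* Freeze the remaining coordinates, and divide $[-1,1]^K$ into cubes of side $\Lambda^{-C}$. In each cube meeting $\mathcal E$, choose $\xi_*\in\mathcal E$ and its function $F$. By the $C^3$ bounds, (14) holds throughout the cube if the side is small enough.

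Let $\tau=\delta^{1/(4C_q)}$. We may assume that $\tau$ is smaller than a large negative power of $\Lambda$, since otherwise the lemma is trivial. By (13) with $A=1/\tau$, the part of $\mathcal E$ where $s_q(D\tilde F)\ge\tau$ has relative measure at most $\delta^{q-1/4}$.

At every other point, $|\nabla(a\cdot\tilde F)|\le\Lambda^C\tau$ for some $a$ in a fixed $\tau$-net of unit vectors. The second alternative in (14) then holds. Apply (13) to $f=\nabla(a\cdot\tilde F)$ and sum over the net. These points have relative measure at most $\Lambda^C\tau^{r-1}\le\Lambda^C\delta^2$. ∎

*Proof of Proposition 4.* For $2\le n\le2d$ we claim that

$$\mathbf P\big(\mathcal A_n(\delta)\setminus\mathcal A_{n+1}(1/\Lambda)\big)\le\Lambda^C\delta^{3/4}.\tag{15}$$

We may assume $\delta\le\Lambda^{-C}$ with $C$ large. Take a time grid of mesh $\delta J^{-C}$. On the event in (15), at some grid time there are $n$ consecutive eigenvalues within $2\delta$ of each other and at distance at least $c/\Lambda$ from the rest.

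Whenever this group has width at most $2\delta$, its matrix $M$ is within $C\delta$ of a scalar matrix. Lemmas 7 and 9 therefore bound the probability by $\Lambda^C\delta^{7/4}$ for each grid time and each group. Summing proves (15).

Start from Lemma 5 and induct downward on $n$. At each step choose $\Lambda=\Lambda_J\delta^{-c'}$ with $c'$ small. This gives $\mathbf P(\mathcal A_2(\delta))\le\Lambda_J^C\delta^c$.

Outside $\mathcal A_2(1/\Lambda)$, (P) gives $|\ddot R_{jkl}|\le\Lambda^C$. Suppose $|R_{jkl}|+|\dot R_{jkl}|\le\delta$ at some time. By Taylor's formula, $|R_{jkl}|\le\Lambda^C\delta$ at a point of a grid of mesh $\sqrt\delta$. By Lemmas 8 and 9, the total probability of this is at most $\Lambda^C\delta^{-1/2}\delta^{3/4}$. Choosing $\Lambda=\Lambda_J\delta^{-c'}$ once more completes the proof. ∎

## 4. A Diophantine solution is the only possible limit

This section is deterministic.

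**Proposition 10.** *Assume (4). Let $\bar Y\in L^\infty(0,T;H^s)$ solve (2)–(3) with datum $Y_0$, and suppose $\bar\theta$ is Diophantine. Then $\bar Y$ is the only solution in this space with that datum. Every admissible family on $[0,T]$ converges to it as in Theorem 1(a).*

### 4.1 Compactness

Consider an admissible family. We drop the superscript $\varepsilon$ in identities. Since $\theta$ is transported and $\theta^{-1}v=\theta^{-1}u+\nabla\psi$, the momentum equation becomes

$$\theta^{-1}u_t+\nabla(\psi_t+p/\varepsilon)=G+O(\varepsilon),\qquad G=G_0+G_1+G_2,\tag{16}$$

where

$$
\begin{aligned}
G_0&=B\cdot\nabla B-\tfrac12\nabla|B|^2-\theta^{-1}u\cdot\nabla u,\\
G_1&=-\nabla\psi\cdot\nabla u-u\cdot\nabla\nabla\psi,\\
G_2&=\tfrac12|\nabla\psi|^2\nabla\theta-\tfrac12\nabla\big(\theta|\nabla\psi|^2+(\gamma-2)p^2\big).
\end{aligned}
$$

The two terms on the left of (16) are orthogonal in $L^2(\theta\,dx)$, so each is bounded in $L^2$. Hence, in $L^2$ and uniformly in time,

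$$Y_t=O(1),\qquad\varepsilon p_t=L_\theta\psi+O(\varepsilon),\qquad\varepsilon\psi_t=-p+O(\varepsilon).\tag{17}$$

Along a subsequence, $Y^\varepsilon\to Y$ in $C([0,T];H^{s-1})$, while $W^\varepsilon\rightharpoonup0$ and $\frac12|\nabla\psi^\varepsilon|^2\rightharpoonup m$ weakly-* in $L^\infty H^s$. The limit solves (2) with this function $m$, which we must identify.

System (1) conserves the energy

$$\int\frac{1+\varepsilon p}{2\theta}|v|^2+\frac{|B|^2}2+\frac{(1+\varepsilon p)^\gamma-1-\gamma\varepsilon p}{\gamma(\gamma-1)\varepsilon^2}.$$

Therefore

$$\tfrac12\int\big(\theta^{-1}|u|^2+|B|^2\big)+\tfrac12\int\big(p^2+\theta|\nabla\psi|^2\big)\ \text{ is constant up to }O(\varepsilon).\tag{18}$$

### 4.2 Balance laws for finitely many modes

Let $I_j^\varepsilon(t)$ be the action of mode $j$. Given $N$, write

$$W=\sum_{j\le N}W_j+W_>,\qquad W_j=(p_j\phi_j,\psi_j\phi_j),\qquad H^\varepsilon=\tfrac12\int\big(p_>^2+\theta|\nabla\psi_>|^2\big).$$

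**Lemma 11.** *Suppose that on $[0,t_1]$ the eigenvalues $\lambda_1,\dots,\lambda_N$ of the limit $\theta(t)$ are simple, and that for almost every $t$*

$$|\omega_j\pm\omega_k|\ne\omega_l\qquad(j,k\le N,\ l\ge1).\tag{19}$$

*Then along a subsequence $I_j^\varepsilon\to\tilde I_j$ and $H^\varepsilon\to H$ uniformly on $[0,t_1]$. The limits are Lipschitz, and*

$$m=\sum_{j\le N}\frac{\tilde I_j}{2\omega_j}|\nabla\phi_j|^2+m_>,\qquad\|m_>\|_{L^1}\le CH,\tag{20}$$

$$|\tilde I_j'|\le K_j\tilde I_j^{1/2}H,\qquad|H'|\le CH+\sum_{j\le N}\omega_j|\tilde I_j'|.\tag{21}$$

*Here $K_j=Cj^C/\min_tg_j$, and $C$ does not depend on $N$.*

*Proof.* For small $\varepsilon$, the first $N$ eigenvalues of $\theta^\varepsilon$ are simple. We choose their eigenfunctions continuous in $t$ and converging to those of $\theta$. They satisfy

$$\dot\lambda_j=b_{jj}(\theta_t),\qquad\dot\phi_j=-\sum_{k\ne j}\frac{b_{jk}(\theta_t)}{\lambda_k-\lambda_j}\phi_k,\qquad\theta_t=-u\cdot\nabla\theta-\theta\nabla\psi\cdot\nabla\theta .$$

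By Bessel's inequality, $\sum_{k\ge1}b_{jk}(h)^2/\lambda_k\le C\|h\nabla\phi_j\|_{L^2}^2$. So the linear maps $\theta_t\mapsto\dot\lambda_j$ and $\theta_t\mapsto\dot\phi_j$ have $L^2$ operator norms at most $K_j$.

Test the equation for $p$ with $\phi_j$, and (16) with $\theta\nabla\phi_j$. This gives $\varepsilon\dot z_j=-i\omega_jz_j+O(\varepsilon)$ and

$$
\begin{aligned}
\omega_j\dot I_j^\varepsilon={}&p_j\Big[\int pv\cdot\nabla\phi_j+\int p\dot\phi_j\Big]+\psi_j\Big[\int\theta G\cdot\nabla\phi_j+\lambda_j\int\psi\dot\phi_j\Big]\\
&-\frac{\dot\lambda_j}{4\lambda_j}\operatorname{Re}z_j^2+O(\varepsilon).
\end{aligned}\tag{22}
$$

Thus the $I_j^\varepsilon$ are uniformly Lipschitz and converge along a subsequence. By (18), so does $H^\varepsilon$.

Up to $O(\varepsilon)$, the right side of (22) has the form

$$\operatorname{Re}\big(\bar z_j[A_0+A_1(W)+A_2(W,W)]\big).$$

Here $A_n$ is an $n$-linear form on $L^2\times H^1$ that depends only on $Y^\varepsilon$ and converges uniformly in time. To see that these forms are bounded, integrate by parts in the term $u\cdot\nabla\nabla\psi$ of $G_1$ and in the gradient term of $G_2$. The latter gives

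$$\int\theta G_2\cdot\nabla\phi_j=\tfrac12\int\theta|\nabla\psi|^2\nabla\theta\cdot\nabla\phi_j-\tfrac{\lambda_j}2\int\big(\theta|\nabla\psi|^2+(\gamma-2)p^2\big)\phi_j .$$

In particular $\|A_2\|\le K_j$.

*Weak limits of products.* Let $a^\varepsilon$ be a monomial in the $z_j$ and $\bar z_j$, $j\le N$. Then $\varepsilon\dot a^\varepsilon=i\varpi a^\varepsilon+o(1)$, where $\varpi(t)$ is the corresponding signed sum of limiting frequencies. By (17), any weak limit $(P,\Psi)$ of $a^\varepsilon W^\varepsilon$ satisfies, for almost every $t$,

$$P=i\varpi\Psi,\qquad L_\theta\Psi=\varpi^2\Psi,\qquad\textstyle\int\Psi=0 .$$

Simplicity and (19) now give, for $j,k\le N$,

$$z_j(W-W_j)\rightharpoonup0,\qquad z_jz_kW\rightharpoonup0,\qquad z_j\bar z_kW\rightharpoonup0.\tag{23}$$

The equation for $z_j$ also gives $z_j\rightharpoonup0$ and $z_j^2\rightharpoonup0$.

*Passing to the limit in (22).* The term $A_0$ disappears. By (23), we may replace $W$ by $W_j$ in $A_1$. The brackets in (22) then contribute nothing to $A_1$, because $\int\phi_j\,u\cdot\nabla\phi_j=0$, variations of $\phi_j$ are orthogonal to $\phi_j$, and

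$$\int\theta\nabla\phi_j\cdot(\nabla\phi_j\cdot\nabla u+u\cdot\nabla\nabla\phi_j)=\int\theta\nabla\phi_j\cdot\nabla(u\cdot\nabla\phi_j)=\lambda_j\int\phi_j\,u\cdot\nabla\phi_j=0 .$$

What remains of $A_1$ is a uniformly convergent coefficient times $\operatorname{Re}z_j^2$, which tends weakly to zero.

By (23) again, $A_2(W,W)$ may be replaced by $A_2(W_>,W_>)$. Its contribution is at most $CK_j|z_j|H^\varepsilon$. This proves the first inequality in (21).

Next, (23) and $z_j^2\rightharpoonup0$ give

$$\psi_j\nabla\psi\rightharpoonup(\tilde I_j/\omega_j)\nabla\phi_j,\qquad\psi_j\nabla\psi_>\rightharpoonup0 .$$

This proves (20), with $m_>$ the weak limit of $\frac12|\nabla\psi_>|^2$. Finally, by (2) and (20),

$$\frac d{dt}\,\tfrac12\int(\theta^{-1}|u|^2+|B|^2)=\int m\,u\cdot\nabla\theta=-\sum_{j\le N}\tilde I_j\dot\omega_j+\int m_>u\cdot\nabla\theta .$$

Combining this with the limit of (18) gives $H'=-\sum_{j\le N}\omega_j\tilde I_j'-\int m_>u\cdot\nabla\theta$. ∎

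### 4.3 Proof of Proposition 10

Let $Y$ be a subsequential limit, and let $c$ be the constant in (6) for $\bar\theta$. Choose $\kappa\le\kappa(c/2)$ as in (7). Then $\bar Y$ solves (2) with $m=m^\kappa(\bar\theta)$.

Fix $b\in(\beta,\alpha)$ and put $\delta_N=e^{-N^b}$. Let $[0,t_N]$ be the largest subinterval of $[0,T]$ starting at $0$ on which

$$\|Y-\bar Y\|_{s-1}\le\delta_N .$$

We show that $t_N=T$ for large $N$. All constants below are independent of $N$.

By (5), a violation of (19) involves only indices at most $J=C_0N$. By (5) and (P), the quantities in (6) with indices at most $J$ differ for $Y$ and $\bar Y$ by at most $e^{CJ^\beta}\delta_N$ on $[0,t_N]$. Here we use $\dot\lambda_j=-\int(u\cdot\nabla\theta)|\nabla\phi_j|^2$.

Since $b>\beta$, the path $\theta$ satisfies (6) for these indices with constant $c/2$. Each of the corresponding $C^1$ functions $R_{jkl}$ therefore has only isolated zeros. So Lemma 11 applies, with $K_j\le Ce^{2j^\beta}$.

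Initially $\tilde I_j(0)=I_j$ and

$$H(0)=\sum_{j>N}\omega_jI_j\le Ce^{-N^\alpha/2}.$$

As long as $H\le\delta_N$, the first inequality in (21) gives $\tilde I_j^{1/2}\le I_j^{1/2}+TK_j\delta_N$. Hence

$$\sum_{j\le N}\omega_jK_j\tilde I_j^{1/2}\le\sum_j\omega_jK_jI_j^{1/2}+T\delta_N\sum_{j\le N}\omega_jK_j^2\le C .$$

Thus $\sum_{j\le N}\omega_j|\tilde I_j'|+|H'|\le CH$, and Gronwall's lemma gives

$$H+\sum_{j\le N}\omega_j|\tilde I_j-I_j|\le Ce^{-N^\alpha/2}.\tag{24}$$

This is much smaller than $\delta_N$, so (24) holds on all of $[0,t_N]$.

The first $N$ cutoffs in $m^\kappa(\theta)$ equal $1$ there. By (20) and (24),

$$\|m-m^\kappa(\theta)\|_{L^1}\le Ce^{-N^\alpha/2}.$$

Both functions are bounded in $H^s$. By interpolation, their difference is $O(e^{-c'N^\alpha})$ in $H^{s-1}$ for some $c'>0$. Lemma 3 now gives

$$\|Y-\bar Y\|_{s-1}\le Ce^{-c'N^\alpha}<\delta_N/2\quad\text{on }[0,t_N].$$

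Therefore $t_N=T$. Letting $N\to\infty$ gives $Y=\bar Y$, so the whole family converges. Estimate (24), with $N$ arbitrary, gives the convergence of each action.

If $Y$ is instead another solution of (2)–(3), then on $[0,t_N]$ the difference $m-m^\kappa(\theta)$ contains only modes $j>N$. The same final argument gives $Y=\bar Y$. ∎

## 5. Proof of Theorem 1

**(a)** By Proposition 4, almost surely all the paths $Y^\kappa$ with $\kappa=1,\frac12,\frac13,\dots$ are Diophantine. In particular, $\theta_0$ satisfies the gap condition in (6). By (7), we can choose one of these $\kappa$ so that $Q_j^\kappa(\theta_0)<1$ for every $j$.

Along $Y^\kappa$, (7) gives $Q_j^\kappa<1$ throughout $[0,T_\kappa]$ for all large $j$. For the finitely many remaining $j$, the same holds on some interval $[0,T]$ by continuity. So $Y^\kappa$ is a Diophantine solution of (2)–(3) on $[0,T]$, and Proposition 10 applies.

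**(c)** For fixed $\kappa$ and small $\mu$, the finitely many derivatives of $\mu m^\kappa$ used in Lemma 3 are bounded by $1$ on the relevant bounded sets. Lemma 3 and Proposition 4 then hold with a time $T_0$ and constants that do not depend on $\kappa$, $\mu$ or the actions.

Given $\eta>0$, choose $J_0$ with $\sum_{J\ge J_0}\Lambda_J^Ce^{-cJ^\beta}<\eta$. With probability at least $1-\eta$, condition (6) then holds on $[0,T_0]$ with constant $e^{-J_0^\beta}$. Choose $\kappa$ for this constant by (7), and then take $\mu$ small. On this event every cutoff equals $1$ on $[0,T_0]$, and Proposition 10 applies.

**(b)** Fix $\kappa=1/n$, and work on the event that all $Q_j^\kappa(\theta_0)<1$. These events cover almost every $\xi$. Define the regular map

$$\mathsf S(\theta)=\sum_j\chi(Q_j^\kappa)\frac{I_j}{2\omega_j}\nabla\phi_j\otimes\nabla\phi_j,\qquad m=\operatorname{tr}\mathsf S .$$

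Take $h=\varphi\cos(\zeta\cdot x/\eta)$ and let $\eta\to0$. Lemma 6 and dominated convergence give, in $L^2$,

$$D\mathsf S(\theta_0)h=-\theta_0^{-1}h\,(\zeta\otimes\mathsf S\zeta+\mathsf S\zeta\otimes\zeta)+o(1).\tag{25}$$

For any $C^1$ map $F$ on $H^s$, almost surely $F(\theta_0)=0$ implies $DF(\theta_0)=0$. Indeed, on each coordinate line the zeros with nonzero derivative are isolated, and the directions $\theta_0e_k$ span a dense subspace.

Apply this to $F=\mathcal P(m\nabla\theta)$. By (25),

$$DF(h)=-\mathcal P(hV)+o(1),\qquad V=2\theta_0^{-1}\mathsf S(\zeta,\zeta)\nabla\theta_0+\nabla m .$$

Moreover $\mathcal P(hV)=h\,(V-(V\cdot\zeta)\zeta)+o(1)$. So, almost surely on $\{F=0\}$, the vector $V$ is parallel to $\zeta$ at every point and for every $\zeta$.

On the same event, $\nabla m\wedge\nabla\theta_0=0$. At a point where $\nabla\theta_0\ne0$, the vector $V$ is then also parallel to $\nabla\theta_0$. Since $d\ge2$, it vanishes for a dense set of $\zeta$, and hence $\mathsf S$ is a scalar matrix at that point. Such points are almost surely dense. So the trace-free part of $\mathsf S(\theta_0)$ vanishes.

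Apply the same observation to this trace-free part. By (25), $m\,(\zeta\otimes\zeta-\mathrm{Id}/d)=0$, so $m=0$. This is impossible when some $I_j>0$. Hence $\{F=0\}$ is a null event. ∎

**Remark.** Parts (a) and (b) also hold when the $\xi_k$ are independent standard Gaussians. Such a variable is the product of a uniform variable on $[-1,1]$ and an independent $\chi_3$-distributed variable $r_k$. The weights $\sigma_kr_k$ almost surely satisfy our assumptions, so we may condition on the $r_k$.

## 6. Compatible data and proof of Theorem 2

### 6.1 Compatible data

Suppose $\Omega$ has a boundary, and let $(p_0,\psi_0)$ have actions satisfying (4). For data $(p,\,u_0+\theta_0\nabla\psi,\,\theta_0)$, use (1) to compute the traces

$$\nu\cdot(\varepsilon\partial_t)^kv|_{t=0},\qquad0\le k\le s-1 .$$

They define a smooth map of $(\varepsilon,p,\psi)\in\mathbb R\times H^s\times H^{s+1}$, near $(0,p_0,\psi_0)$, into $\prod_kH^{s-k-1/2}(\partial\Omega)$. At $\varepsilon=0$ the map is linear, with components

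$$\pm\theta_0\partial_\nu L_{\theta_0}^i\psi\quad(k=2i),\qquad\pm\theta_0\partial_\nu L_{\theta_0}^ip\quad(k=2i+1).$$

These vanish at $(p_0,\psi_0)$, since the eigenfunction expansions converge rapidly. The linear map is onto, by solving successive Neumann problems for $L_{\theta_0}+1$.

The implicit function theorem gives compatible data $(p_0,\psi_0)+O(\varepsilon)$, which we may take with mean zero. So admissible families exist by (U).

### 6.2 Proof of Theorem 2

The mechanism is analogous to Takens chaos in constrained mechanics; see [4].

Use polar coordinates $(r,\varphi)$. The first positive Neumann frequencies of the unit disc are $1.84\ldots$ (double), $3.05\ldots$ and $3.83\ldots$. Hence, for $\theta_0=1+\mu r^2$ with $\mu>0$ small, we have $\lambda_1=\lambda_2=:\lambda<\lambda_3$, and $2\sqrt\lambda$ is not a frequency. Write $\phi_1=f(r)\cos\varphi$ and $\phi_2=f(r)\sin\varphi$.

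The function $f'^2-f^2/r^2$ is nonzero near $r=1$. Choose $a\in C_c^\infty(0,1)$ with $\int a\,(f'^2-f^2/r^2)\,r\,dr<0$, and put $h_\vartheta=a(r)\cos(2\varphi-2\vartheta)$. For some $c_0>0$,

$$\big(b_{ik}(h_\vartheta)\big)_{i,k\le2}=-c_0\begin{pmatrix}\cos2\vartheta&\sin2\vartheta\\ \sin2\vartheta&-\cos2\vartheta\end{pmatrix}.\tag{26}$$

A multiple of the stream function $a(r)\sin2\varphi$ gives a divergence-free field $u_0$ with $-u_0\cdot\nabla\theta_0=h_0$. Our datum is $(p,v,\theta)=(\phi_1,u_0,\theta_0)$.

Fix $\vartheta\in[0,\pi/4]$. For small $\tau>0$, replace $\theta_0$ by $\theta_0+\tau h_\vartheta$, and replace $\phi_1$ by its projection on the first two modes of the new operator. By §6.1 and (U), these data have admissible families with common bounds on a common interval. Any limit $Y^\tau$ satisfies

$$\theta^\tau(t)=\theta_0+\tau h_\vartheta+th_0+O(t^2+\tau^2)\quad\text{in }C^0 .$$

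By (26), $\lambda_2-\lambda_1\ge c(t+\tau)$ on an interval $[0,T]$ independent of $\tau$. After shortening this interval, (19) holds with $N=2$.

Since $H(0)=0$, Lemma 11 gives $H\equiv0$ and constant actions $I_1^\tau,I_2^\tau$. By (18), the quantity

$$\tfrac12\int\theta^{-1}|u|^2+I_1^\tau\omega_1+I_2^\tau\omega_2\tag{27}$$

is constant along $Y^\tau$. The eigenvectors of (26) show that

$$(I_1^\tau,I_2^\tau)\to\frac{(\cos^2\vartheta,\sin^2\vartheta)}{2\sqrt\lambda}\qquad(\tau\to0).$$

Along a sequence $\tau\to0$, the $Y^\tau$ converge in $C([0,T];H^{s-1})$ to some $Y_\vartheta$. By a diagonal choice, $Y_\vartheta$ is the limit of an admissible family for the original datum.

Along $Y_\vartheta$ we have $\lambda_{1,2}(t)=\lambda\mp c_0t+O(t^2)$. Passing to the limit in (27) gives

$$\frac d{dt}\Big|_{t=0^+}\tfrac12\int\theta^{-1}|u|^2=\frac{c_0\cos2\vartheta}{4\lambda}.$$

So the limits $Y_\vartheta$, $0\le\vartheta\le\pi/4$, are pairwise distinct. ∎
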